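\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CI}{\mathcal I}
\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\ve}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\nn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
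\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[A projective de Finetti theorem]{A de Finetti theorem for projective
spaces, Grassmannians and quadrics, and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the random processes indexed by a projective space over an
infinite field whose law is invariant under the projective linear group: they
are exactly the mixtures of independent identically distributed processes. The
same holds for Grassmannians and for isotropic quadrics of dimension at least
three. The proof combines uniformity seminorms and degree lowering with the
freedom to move the hyperplane at infinity. We give two applications:
$(i)$ every subset of $\P^d(\F_q)$ contains the expected number of projective
copies of every finite configuration, with a power saving error that is uniform
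in the dimension and the characteristic, $(ii)$ the uniform order is the only
$\PGL_2(K)$-invariant random linear order on the projective line over a
countably infinite field $K$.
\end{abstract}

\maketitle

\section{Introduction}

Let a group $G$ act on an infinite set $M$. A process $(Y_\xi)_{\xi\in M}$ with
values in a standard Borel space is \emph{$G$-invariant} if
$(Y_{g\xi})_{\xi\in M}$ has the same law for all $g\in G$. It is
\emph{exchangeable} if it is invariant under all finite permutations of $M$; by
de Finetti's theorem it is then a mixture of i.i.d.\ processes. To describe the
$G$-invariant processes for a given action is the characterization problem of
partial exchangeability \cite{A85}. We solve it here for several classical
geometries. Two questions will guide us.
\begin{enumerate}
\item Can a group depending on finitely many parameters force exchangeability?
\item Over a large finite field, can the number of copies of a configuration in
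an arbitrary set depend, to leading order, only on the density of the set?
\end{enumerate}

Groups much smaller than the symmetric group are known to force
exchangeability. Ryll-Nardzewski's theorem \cite{RN57} gives this for the
automorphisms of $(\Q,<)$. Jahel and Tsankov \cite{JT22} proved it for all
transitive $\aleph_0$-categorical structures with no algebraicity and weak
elimination of imaginaries, and Jahel and Perruchaud \cite{JP24}, who call such
groups \emph{de Finetti}, showed that categoricity cannot simply be dropped. In
these results one can fix any finite set and still move every other point along
an infinite orbit. No such freedom is available in a linear group.

For affine groups both questions have a negative answer.

\begin{example}
Let $K$ be a countably infinite field, and choose independently a point $z$ of
the unit circle and a character $\gamma$ of $K^d$ according to Haar measure.
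The process $Y_v:=z\gamma(v)$ is invariant under all invertible affine maps. It
is not exchangeable, as $Y_aY_b=Y_{a'}Y_{b'}$ holds almost surely only when
$a+b=a'+b'$.
\end{example}

Polynomials and nilsequences give further examples. Their role for processes on
$\Z$ invariant under translations and dilations was determined by Jenvey
\cite{J97} and Frantzikinakis \cite{F04}. More recently, Fr\k{a}czyk and
Machado \cite{FM26} classified the random subsets of $\Z^d$, $d\geq3$, that are
invariant under $\mathrm{SL}_d(\Z)\ltimes\Z^d$, and there too random
polynomials appear. We show that all this structure disappears once the affine
group is enlarged to the projective group.

\begin{theorem}[Projective de Finetti theorem]\label{T:Main}
Let $K$ be an infinite field, and let $(G,M)$ be one of the following:
\begin{enumerate}
\item[(a)] $G=\GL_n(K)$, and $M$ is the set of $r$-dimensional subspaces of
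$K^n$, where $1\leq r<n$;
\item[(b)] $\operatorname{char}K\neq2$, $G$ is the orthogonal group of a
non-degenerate isotropic quadratic form in at least five variables, and $M$ is
the set of isotropic lines.
\end{enumerate}
Then every $G$-invariant process indexed by $M$ is exchangeable.
\end{theorem}

For example, invariance of a process on $\P^1(\Q)$ under M\"obius maps
determines its law up to a single random marginal, although the stabilizer of
three points is trivial and four points already have a cross-ratio. To our
knowledge even this case is new, and these are the first de Finetti groups that
are discrete as permutation groups. We have not found the statement recorded as
a conjecture, and we do not settle the characterization problem for all flag
varieties (see Problem~\ref{Pb:flag}).

\subsection*{Projective copies in dense sets}
The proof is quantitative and answers the second question as well. We show in
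Corollary~\ref{C:finite} that a subset of $\P^d(\F_q)$ of density $\alpha$
contains a proportion $\alpha^{k+1}+O(q^{-c})$ of the projective copies of any
set of $k+1$ points. For affine copies there is no such formula, and by
Behrend's construction \cite{B46} a density of $q^{-c}$ does not even guarantee
one copy.

\subsection*{Invariant random orders}
The question of when symmetry forces a random linear order to be uniform was
studied by Angel, Kechris, and Lyons \cite{AKL14}, and in \cite{JT22}. In
Corollary~\ref{C:orders} we show that M\"obius invariance suffices.

\section{Statements of the main results}

\subsection{Independence theorems}
From now on $K$ is finite or countable unless we say otherwise. All actions are
measure preserving actions on standard probability spaces. We write
$g\cdot f:=f\circ g^{-1}$, and $\CI_G$ for the $\sigma$-algebra of
$G$-invariant sets.

\begin{theorem}[Independence of point stabilizers I]\label{T:I}
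For every $k\geq1$ there exist $C,c>0$ such that the following holds for all
$K$ and all $d\geq1$. Let $G=\GL_{d+1}(K)$ act on $(X,\mu)$, let
$\xi_0,\dots,\xi_k\in\P^d(K)$ be distinct, and let $f_i$ be a $1$-bounded
function that is invariant under the stabilizer of $\xi_i$. Then
\begin{equation}\label{E:indep}
\Bigl|\int\prod_{i=0}^kf_i\,d\mu-\int\prod_{i=0}^k\E(f_i|\CI_G)\,d\mu\Bigr|
\leq C|K|^{-c},
\end{equation}
where the right side is $0$ if $K$ is infinite.
\end{theorem}

\begin{theorem}[Independence of point stabilizers II]\label{T:II}
Let $K$ be countably infinite, let $(G,M)$ be as in Theorem~\ref{T:Main}, and
let $G$ act on $(X,\mu)$. If $\xi_0,\dots,\xi_k\in M$ are distinct, and $f_i$
is bounded and invariant under the stabilizer of $\xi_i$, then the left side of
\eqref{E:indep} vanishes.
\end{theorem}

\begin{problem}\label{Pb:flag}
Does Theorem~\ref{T:II} hold for every maximal parabolic subgroup of an
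isotropic simple group? Our argument needs the unipotent radical to be Abelian.
\end{problem}

\subsection{Applications}

\begin{corollary}\label{C:finite}
For every $k\geq1$ there exist $C,c>0$ such that for all $q$ and $d$, all
distinct $\xi_0,\dots,\xi_k\in\P^d(\F_q)$, and all $1$-bounded functions
$u_0,\dots,u_k$ on $\P^d(\F_q)$, we have
$$
\Bigl|\E_{g\in\PGL_{d+1}(\F_q)}\prod_{i=0}^ku_i(g\xi_i)
-\prod_{i=0}^k\E_{\xi\in\P^d(\F_q)}u_i(\xi)\Bigr|\leq Cq^{-c}.
$$
In particular, every set of density greater than $(Cq^{-c})^{1/(k+1)}$ contains
a projective copy of $\{\xi_0,\dots,\xi_k\}$.
\end{corollary}

\begin{remarks}
(1) For fixed $q_0$ and $d$, it follows that a subset of $\P^d(\F_q)$, where
$q$ is a power of $q_0$, containing no subgeometry $\P^d(\F_{q_0})$ has
$O(q^{d-c})$ points, with $c>0$ depending on $q_0$ and $d$.

(2) For $d=1$ the patterns counted are essentially $x+y/(z+a_i)$,
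$i=0,\dots,k$. Three term progressions given by rational functions of one
variable were counted by Bourgain and Chang \cite{BC17} and by Hong and Lim
\cite{HL24}. The extra variable $y$ allows us to avoid algebraic geometry and
to treat every length and every characteristic.
\end{remarks}

\begin{corollary}\label{C:orders}
Let $K$ be countably infinite. The only $\PGL_2(K)$-invariant random linear
order on $\P^1(K)$ is the one induced by independent uniform labels in $[0,1]$.
\end{corollary}

\subsection{Main ideas of the proof}
Choose a hyperplane at infinity. The correlation $\int\prod f_i\,d\mu$ then
becomes an average along a linear pattern, so it is controlled by a uniformity
seminorm of the translation action. This seminorm can be large for affine
actions, as the example shows. However, the correlation does not depend on the
hyperplane, whereas a given linear relation between the points holds for only
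boundedly many hyperplanes in a suitable pencil. This disposes of the linear
obstructions.

It remains to see that there are no obstructions of higher order. That
compatibility with many dilations excludes such obstructions is a principle
known from multiplicative number theory, where it appears in \cite{K86} for
Fourier coefficients and in \cite{FH17} for Gowers norms. In place of an
inverse theorem we use the degree lowering method of Peluse \cite{P19} and
Peluse and Prendiville \cite{PP24}. It was brought to ergodic theory by
Frantzikinakis \cite{F23}, and to actions of fields by Best and Ferr\'e
Moragues \cite{BF22}. Proposition~\ref{P:joining} is a quantitative form of
their criterion, phrased for joinings, and we prove it in full. Finally,
Theorem~\ref{T:II} is deduced from the case $d=1$ of Theorem~\ref{T:I} using a
concatenation theorem of Tao and Ziegler \cite{TZ16}.

\subsection{Notation and conventions}
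The letter $V$ denotes a finite dimensional vector space over $K$. A
\emph{system} is an action $(T^v)_{v\in V}$ of its additive group on $(X,\mu)$,
and $T^vf:=f\circ T^v$. \emph{Eigenfunctions} are always taken to have modulus
$1$. A \emph{joining} is a measure on $X^{k+1}$ with marginals $\mu$ that is
invariant under the diagonal action; $\pi_i$ is the $i$-th projection. In a
finite group, every F\o lner set is taken to be the whole group. We write $\CC$
for complex conjugation, $\Delta_hf:=T^hf\cdot\overline f$, and
$\Delta_{(h_1,\dots,h_s)}:=\Delta_{h_s}\cdots\Delta_{h_1}$.

\section{Uniformity seminorms and linear patterns}

\subsection{The seminorms}
For subspaces $H_1,\dots,H_s$ of $V$ and bounded $f$, let
$$
\nn f_{H_1}:=\norm{\E(f|\CI_{H_1})}_{L^2},\qquad
\nn f_{H_1,\dots,H_s}^{2^s}:=\lim_{N\to\infty}\E_{h\in\Phi_N}
\nn{\Delta_hf}_{H_1,\dots,H_{s-1}}^{2^{s-1}},
$$
where $(\Phi_N)$ is a F\o lner sequence in $H_s$. The limit exists and is the
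same for all F\o lner sequences; see \cite{HK05,H09}, and \cite{TZ16} for
countable Abelian groups. When all the $H_i$ equal $V$ we write $\nn f_s$.

If the system is ergodic, then $\nn f_1=|\int f\,d\mu|$. Also, by Wiener's
lemma, $\nn f_2^4=\sum_\chi|\langle f,\chi\rangle|^4$, where $\chi$ runs over
an orthonormal basis of the span of the eigenfunctions. So for $1$-bounded $f$
there is an eigenfunction $\chi$ such that
\begin{equation}\label{E:U2}
\int f\chi\,d\mu\geq\nn f_2^4,
\end{equation}
the integral being real.

\subsection{Control of linear patterns}
Let $\CA$ be a subspace of $\End(V)$, let $v_0,\dots,v_k\in V$, and let
$(\Psi_N)$ be a F\o lner sequence in $\CA$. The set of joinings is compact.
Hence every sequence of $N$ has a subsequence along which
$$
\E_{A\in\Psi_N}\int\prod_{i=0}^kT^{Av_i}f_i\,d\mu\longrightarrow
\int f_0\otimes\dots\otimes f_k\,d\nu
$$
for all bounded $f_i$, where $\nu$ is a joining. We call $\nu$ a \emph{limit
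joining}. It is invariant under $T^{Av_0}\times\dots\times T^{Av_k}$ for every
$A\in\CA$. The next lemma is the usual van der Corput estimate
(compare \cite{H09}).

\begin{lemma}\label{L:control}
Let $k\geq1$, and let $\nu$ be a joining with this invariance property. Put
$H_i:=\CA(v_0-v_i)$. For $1$-bounded $f_0,\dots,f_k$ we have
$$
\Bigl|\int f_0\otimes\dots\otimes f_k\,d\nu\Bigr|\leq\nn{f_0}_{H_1,\dots,H_k}.
$$
\end{lemma}

\begin{proof}
The maps $T^{A(v_0-v_k)}\times\dots\times T^{A(v_k-v_k)}$, $A\in\CA$, preserve
$\nu$ and fix the last coordinate. By the Cauchy--Schwarz inequality and the
mean ergodic theorem, the square of the left side is at most
$$
\lim_{N\to\infty}\E_{A\in\Psi'_N}\int\bigotimes_{i=0}^{k-1}
\Delta_{A(v_i-v_k)}f_i\,d\nu
$$
for any F\o lner sequence $(\Psi'_N)$ in $\CA$. Splitting the linear map
$A\mapsto A(v_0-v_k)$, we choose this sequence so that $A(v_0-v_k)$ is
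uniformly distributed on the terms of a F\o lner sequence in $H_k$. If $k=1$,
the limit is $\nn{f_0}_{H_1}^2$. If $k>1$, we apply the induction hypothesis to
the image of $\nu$ on the first $k$ coordinates. H\"older's inequality then
bounds the limit by $\nn{f_0}_{H_1,\dots,H_k}^2$.
\end{proof}

\section{A criterion for a joining to be nearly a product}

\subsection{Degree lowering}
Let $\Phi=\Phi_1\times\dots\times\Phi_s$ be a product of finite sets, $s\geq1$.
For $h^0,h^1\in\Phi$ and $\omega\in\{0,1\}^s$, put
$h^\omega:=(h_1^{\omega_1},\dots,h_s^{\omega_s})$. We say that a family of
functions $(b_h)_{h\in\Phi}$ is \emph{of lower order} if it is a product of
$1$-bounded families, each independent of at least one coordinate of $h$. For
such a family, and any bounded functions $W_h$ on a probability space, we have
\begin{equation}\label{E:box}
\Bigl|\E_{h\in\Phi}\int b_hW_h\Bigr|^{2^s}\leq
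\E_{h^0,h^1\in\Phi}\int\prod_{\omega\in\{0,1\}^s}\CC^{|\omega|}W_{h^\omega}.
\end{equation}
This follows by applying the Cauchy--Schwarz inequality $s$ times at each
point, and then Jensen's inequality.

\begin{lemma}\label{L:lower}
Let $\pi\colon(\Omega,\nu)\to(X,\mu)$ be a factor map of systems, with $X$
ergodic. Let $\CP$ be a family of $1$-bounded functions on $\Omega$ that is
closed under products, conjugation, and translations. Suppose that
\begin{equation}\label{E:eigen}
\Bigl|\int F\cdot\chi\circ\pi\,d\nu\Bigr|\leq\ve
\end{equation}
for all $F\in\CP$ and all non-constant eigenfunctions $\chi$ of $X$. Let
$F\in\CP$, $D:=\E(F|X)$, $s\geq0$, and $\delta:=\nn D_{s+2}^{2^{s+2}}$. Then
$\delta\leq\nn D_1+\ve$ if $s=0$, and
$$
(\delta/4)^{2^s+2}\leq\nn D_{s+1}^2+\ve\qquad\text{if }s\geq1.
$$
\end{lemma}

\begin{proof}
The case $s=0$ follows from \eqref{E:U2} and \eqref{E:eigen}. Let $s\geq1$. We
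can assume that $\beta:=(\delta/4)^{2^s}-\ve$ is positive. Let $\kappa>0$.

The limits defining the seminorms are the same along all F\o lner sequences, so
they are uniform over translates of the F\o lner sets. Hence we can choose
finite sets $\Phi_1,\dots,\Phi_s\subset V$, one after the other, such that
\begin{gather}
\label{E:Phi1}
\E_{h\in\Phi}\nn{\Delta_hD}_2^4\geq\delta/2,\\
\label{E:Phi2}
\E_{h^0,h^1\in\Phi}\Bigl|\int\Delta_{h^1-h^0}D\,d\mu\Bigr|^2
\leq\nn D_{s+1}^{2^{s+1}}+\kappa.
\end{gather}
By \eqref{E:U2}, for every $h\in\Phi$ there is an eigenfunction $\chi_h$ with
$a(h):=\int\Delta_hD\cdot\chi_h\,d\mu\geq\nn{\Delta_hD}_2^4$. Let
$S:=\{h\in\Phi\colon a(h)\geq\delta/4\}$. By \eqref{E:Phi1} we have
$\E_{h\in\Phi}\mathbf 1_S(h)a(h)\geq\delta/4$.

\smallskip
\emph{Step 1: many relations between the $\chi_h$.}
Put $\sigma(h):=h_1+\dots+h_s$. Then $\Delta_hD=b_h\cdot T^{\sigma(h)}D$, where
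$(b_h)$ is of lower order. Since $T^vD=\E(T^vF|X)$, we have
$$
a(h)=\int(b_h\chi_h)\circ\pi\cdot T^{\sigma(h)}F\,d\nu.
$$
We apply \eqref{E:box} with
$W_h:=\mathbf 1_S(h)\,\chi_h\circ\pi\cdot T^{\sigma(h)}F$, and get
$$
(\delta/4)^{2^s}\leq\E_{h^0,h^1\in\Phi}\prod_\omega\mathbf 1_S(h^\omega)
\int F_{h^0,h^1}\cdot\chi_{h^0,h^1}\circ\pi\,d\nu,
$$
where $F_{h^0,h^1}\in\CP$ and
$\chi_{h^0,h^1}:=\prod_\omega\CC^{|\omega|}\chi_{h^\omega}$ is an
eigenfunction. By \eqref{E:eigen}, the pairs for which it is not constant
contribute at most $\ve$. So we can fix $h^1$ such that, for a proportion at
least $\beta$ of the $h^0\in\Phi$, we have $h^0\in S$ and $\chi_{h^0,h^1}$ is
constant.

\smallskip
\emph{Step 2: removing the eigenfunctions.}
For these $h=h^0$, the function $\chi_h$ is a unimodular multiple of
$$
b'_h:=\prod_{\omega\neq0}\CC^{|\omega|+1}\chi_{h^\omega}.
$$
This formula defines a family of lower order on all of $\Phi$. Therefore
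$$
\beta(\delta/4)^2\leq
\E_{h\in\Phi}\Bigl|\int b_hb'_h\,T^{\sigma(h)}D\,d\mu\Bigr|^2.
$$
We write the square as an integral over $X\times X$, and apply \eqref{E:box}
with $W_h:=T^{\sigma(h)}D\otimes T^{\sigma(h)}\overline D$. The right side of
\eqref{E:box} is then the left side of \eqref{E:Phi2}. Letting $\kappa\to0$
gives $\beta(\delta/4)^2\leq\nn D_{s+1}^2$, which implies the claim.
\end{proof}

\subsection{The criterion}

\begin{proposition}\label{P:joining}
Let $k,s\geq1$. There exist $C,c>0$, depending only on $k$ and $s$, with the
following property. Let $\nu$ be a joining of $k+1$ copies of an ergodic
system, let $0\leq\eta\leq1$, and suppose that
\begin{enumerate}
\item[(i)] $|\int f_0\otimes\dots\otimes f_k\,d\nu|\leq\min_j\nn{f_j}_s$ for
all $1$-bounded $f_i$;
\item[(ii)] $|\int\chi_0\otimes\dots\otimes\chi_k\,d\nu|\leq\eta$ for all
eigenfunctions $\chi_i$ that are not all constant.
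\end{enumerate}
Then for all $1$-bounded $f_i$ we have
\begin{equation}\label{E:product}
\Bigl|\int f_0\otimes\dots\otimes f_k\,d\nu-\prod_{i=0}^k\int f_i\,d\mu\Bigr|
\leq C\eta^c.
\end{equation}
\end{proposition}

\begin{proof}
For $J\subset\{0,\dots,k\}$, say that a tuple of $1$-bounded functions has
\emph{type $J$} if $f_i$ is an eigenfunction for all $i\notin J$. Let $\ve_J$
be the supremum of the left side of \eqref{E:product} over these tuples.
Non-constant eigenfunctions have mean zero, so (ii) gives
$\ve_\emptyset\leq\eta$. It suffices to show that if $j\in J$ and
$\ve:=\ve_{J\setminus\{j\}}$, then $\ve_J\ll\ve^{c'}$. Here $c'>0$ and the
implied constant depend only on $k$ and $s$.

Let $\CP$ be the absolutely convex hull of the functions
$\prod_{i\neq j}f_i\circ\pi_i$ arising from tuples of type $J$. It contains
$1$, and is closed under products, conjugation, and translations. By the
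definition of $\ve$, it satisfies \eqref{E:eigen} with $\pi=\pi_j$.

Fix a tuple of type $J$ and put
$$
F:=\prod_{i\neq j}f_i\circ\pi_i,\qquad
F_0:=\frac12\Bigl(F-\int F\,d\nu\Bigr)\in\CP.
$$
Let $D$ be the conditional expectation of $F_0$ with respect to $\pi_j$,
regarded as a function on $X$. Then $\nn D_1=0$, and $s-1$ applications of
Lemma~\ref{L:lower} give $\nn D_s\ll\ve^{2c'}$ for some $c'\in(0,1)$. By (i)
and convexity,
$$
\norm D_{L^2}^2=\int F_0\cdot\overline D\circ\pi_j\,d\nu\leq\nn D_s.
$$
It follows that
$$
\Bigl|\int F\cdot f_j\circ\pi_j\,d\nu-\int F\,d\nu\int f_j\,d\mu\Bigr|
=2\Bigl|\int Df_j\,d\mu\Bigr|\ll\ve^{c'}.
$$
Finally, replacing $f_j$ by $1$ gives a tuple of type $J\setminus\{j\}$, so
$\int F\,d\nu$ is within $\ve$ of $\prod_{i\neq j}\int f_i\,d\mu$. This
completes the proof.
\end{proof}

\section{Projective spaces}

\subsection{Patterns without a common linear relation}

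\begin{proposition}\label{P:generic}
For every $k\geq1$ there exist $C,c>0$ with the following property. Let $\CT$
be a finite non-empty set, and for $t\in\CT$ let $v_0(t),\dots,v_k(t)\in V$ be
distinct. Let $0\leq\eta\leq1$, and suppose that for every non-zero
$\theta\in K^{k+1}$ the equations
\begin{equation}\label{E:relation}
\sum_{i=0}^k\theta_i=0,\qquad\sum_{i=0}^k\theta_iv_i(t)=0
\end{equation}
hold for at most $\eta|\CT|$ values of $t$. Then for every system, every
F\o lner sequence $(\Psi_N)$ in $\End(V)$, and all $1$-bounded $f_i$, we have
$$
\limsup_{N\to\infty}\Bigl|\E_{t\in\CT}\E_{A\in\Psi_N}
\int\prod_{i=0}^kT^{Av_i(t)}f_i\,d\mu
-\int\prod_{i=0}^k\E(f_i|\CI_V)\,d\mu\Bigr|\leq C\eta^c.
$$
\end{proposition}

\begin{proof}
By the ergodic decomposition and Fatou's lemma we can assume that the system is
ergodic. Take a subsequence that realizes the upper limit and along which there
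is a limit joining $\nu_t$ for every $t$. We check the hypotheses of
Proposition~\ref{P:joining} for $\nu:=\E_{t\in\CT}\nu_t$ and $s:=k$.

We have $\End(V)w=V$ for $w\neq0$. So (i) follows from Lemma~\ref{L:control},
in which any index can play the role of $0$.

For (ii), let $\gamma_i\in\widehat V$ be the eigenvalue of $\chi_i$; by
ergodicity these are not all trivial. We regard $\widehat V$ as a vector space
over $K$, with $(a\gamma)(v):=\gamma(av)$. Choose a $K$-linear functional on
$\widehat V$ whose values $\theta_i$ at the $\gamma_i$ are not all zero.
Suppose that $\int\chi_0\otimes\dots\otimes\chi_k\,d\nu_t\neq0$. The invariance
properties of $\nu_t$ give
$$
\prod_{i=0}^k\gamma_i\bigl(x+Av_i(t)\bigr)=1
\qquad\text{for all }x\in V,\ A\in\End(V).
$$
Taking $A=0$, and then $x=0$ and $A$ of rank one, we get $\sum_i\gamma_i=0$ and
$\sum_i\ell(v_i(t))\gamma_i=0$ for every linear form $\ell$ on $V$. Applying
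the functional gives \eqref{E:relation}. Since $\theta$ does not depend on $t$,
this happens for at most $\eta|\CT|$ values of $t$, and (ii) follows.
\end{proof}

We also need an elementary lemma.

\begin{lemma}\label{L:gram}
Let $(x_i)_{i\in I}$ be vectors in a Hilbert space, all of the same norm at
most $1$, such that $\langle x_i,x_j\rangle$ has the same value for all
$i\neq j$. Then there is a vector $\bar x$ such that
$\norm{\E_{i\in S}x_i-\bar x}^2\leq2/|S|$ for all finite non-empty
$S\subset I$. It is fixed by every unitary operator that induces a permutation
of the indexed family.
\end{lemma}

\begin{proof}
Let $a:=\norm{x_i-x_j}^2/2\leq2$, where $i\neq j$. If $\sum w_i=0$, then
$\norm{\sum w_ix_i}^2=a\sum|w_i|^2$. If $I$ is finite, take
$\bar x:=\E_{i\in I}x_i$. Otherwise the averages over $S$ converge as
$|S|\to\infty$, and we take their limit.
\end{proof}

\subsection{Proof of Theorem~\ref{T:I}}
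We can assume that $|K|>2(k+1)^2$. For $\xi=g\xi_i$ put $f_i^\xi:=g\cdot f_i$.
This is well defined, and $g\cdot f_i^\xi=f_i^{g\xi}$ for all $g$ and $\xi$.
Hence
\begin{equation}\label{E:Lambda}
\Lambda:=\int\prod_{i=0}^kf_i\,d\mu=\int\prod_{i=0}^kf_i^{g\xi_i}\,d\mu
\qquad\text{for all }g\in G.
\end{equation}
We identify $v\in V:=K^d$ with the point $[1:v]$. The translations of $V$ form
a subgroup of $G$. They define a system such that $f_i^v=T^v\phi_i$, where
$\phi_i:=f_i^0$.

\subsubsection*{Moving the hyperplane at infinity}
Let $w_i\in K^{d+1}$ represent $\xi_i$. A vector space over $K$ is not a union
of a finite number, less than $|K|$, of hyperplanes. So there is a linear form
$\ell'$ that vanishes at no $w_i$, and we scale the $w_i$ so that
$\ell'(w_i)=1$. For the same reason there is a linear form $\ell$ whose values
$a_i:=\ell(w_i)$ are distinct.

Let $\CT$ be a finite subset of $K\setminus\{-a_0,\dots,-a_k\}$ with
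$|\CT|\geq k$. For $t\in\CT$, choose $g_t\in G$ with first row $\ell+t\ell'$.
Then
$$
\frac{g_tw_i}{a_i+t}=\bigl(1,v_i(t)\bigr)
$$
for distinct vectors $v_i(t)\in V$. If \eqref{E:relation} holds, then
$\sum_i\theta_iw_i/(a_i+t)=0$, and applying $\ell'$ gives
$$
\sum_{i=0}^k\frac{\theta_i}{a_i+t}=0.
$$
The poles are distinct, so for $\theta\neq0$ this equation has at most $k$
solutions. Thus Proposition~\ref{P:generic} applies with $\eta:=k/|\CT|$.

\subsubsection*{Averaging over the linear group}
By \eqref{E:Lambda}, for every $t\in\CT$ and every invertible $A\in\End(V)$,
$$
\Lambda=\int\prod_{i=0}^kT^{Av_i(t)}\phi_i\,d\mu.
$$
If $K$ is finite, the proportion of singular $A$ is at most $1/(|K|-1)$, and we
take $\CT$ as large as possible. If $K$ is infinite, let $\Psi_N$ consist of
the matrices with entries in the $N$-th term of a F\o lner sequence in $K$. The
proportion of singular matrices then tends to $0$ by the Schwartz--Zippel
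lemma, and after taking $N\to\infty$ we let $|\CT|\to\infty$. In both cases
Proposition~\ref{P:generic} gives
$$
\Bigl|\Lambda-\int\prod_{i=0}^k\E(\phi_i|\CI_V)\,d\mu\Bigr|\ll_k|K|^{-c}.
$$

\subsubsection*{The main term}
Since $G$ is $2$-transitive on $\P^d(K)$, Lemma~\ref{L:gram} applies to the
family $(f_i^\xi)_\xi$. The vector it provides is $G$-invariant and has the
same conditional expectation on $\CI_G$ as $f_i$, so it equals
$\E(f_i|\CI_G)$. Letting $S$ run through a F\o lner sequence in $V$, we get
$$
\norm{\E(\phi_i|\CI_V)-\E(f_i|\CI_G)}_{L^2}^2\leq2/|K|.
$$
This proves \eqref{E:indep}.\qed

\section{Grassmannians and quadrics}
In this section $K$ is countably infinite and $(G,M)$ is as in
Theorem~\ref{T:Main}.

\subsection{Geometric input}
The action of $G$ on $M$ is transitive and has the following properties.
\begin{enumerate}
\item[(A)] The set $M$ contains a vector space $V$, into which every finite
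subset of $M$ can be moved by $G$. The group $G$ contains a subgroup
$V\rtimes L$ acting affinely on $V$, and $L$ induces all non-zero scalar maps.
\item[(B)] Given finitely many non-zero $w_i\in V$ and proper subspaces $W_j$,
there is $l\in L$ with $lw_i\notin W_j$ for all $i,j$.
\item[(C)] There is a homomorphism $\GL_2(K)\to G$ and an equivariant embedding
$\P^1(K)\to M$. They take the affine line and its translations to a
one-dimensional subspace $U\subset V$ and the translations by $U$.
\item[(D)] There is a $G$-orbit $O\subset M\times M$ such that for every
$\zeta\in M$ the set $\{v\in V\colon(\zeta,v)\notin O\}$ lies in the zero set
of a non-zero polynomial, of degree bounded independently of $\zeta$.
\end{enumerate}

In case (a), we embed $V:=\Hom(K^r,K^{n-r})$ in $M$ by taking graphs, and let
$L:=\GL_r(K)\times\GL_{n-r}(K)$. Property (A) holds because finitely many
subspaces of the same dimension have a common complement. For (C), use the
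group $\GL_2(K)$ acting on the basis vectors $e_1,e_{r+1}$. For (D), let $O$
consist of the pairs whose sum has dimension $\min\{2r,n\}$, and use a maximal
minor.

In case (b), write the form as $xy+Q(v)$, where $v\in V$ and $\dim V\geq3$, and
identify $v$ with the line through $(1,v,-Q(v))$. Translations are given by
Eichler transformations. We let $L$ be generated by $\SO(Q)$ and the maps
$(x,v,y)\mapsto(\lambda^{-1}x,v,\lambda y)$. By Witt's theorem the
non-orthogonal pairs form an orbit $O$, and (D) holds with polynomials of
degree at most $2$. Given finitely many points, (D) provides an isotropic line
orthogonal to none of them. Moving it to $(0,0,1)$ gives (A). For (C), take
$U:=Kw$ with $Q(w)\neq0$; the special orthogonal group of $xy+Q(w)z^2$ is
$\PGL_2(K)$, acting on the conic as on $\P^1(K)$.

Finally, $\GL_r\times\GL_{n-r}$ and $\SO(Q)$ are irreducible rational varieties
and act irreducibly on $V$. So their $K$-points are dense and each condition
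$lw_i\in W_j$ defines a proper closed subset, which proves (B).

\subsection{Concatenation}
We use the following known results, which hold for any system and any
subspaces. Part (3) is the concatenation theorem of Tao and Ziegler
\cite{TZ16}; for the basic facts (1) and (2) see \cite{HK05,H09,TZ16}.

\begin{theorem}\label{T:TZ}
\begin{enumerate}
\item If $H'_i\subset H_i$ for all $i$, then
$\nn f_{H'_1,\dots,H'_s}\geq\nn f_{H_1,\dots,H_s}$.
\item There is an invariant $\sigma$-algebra $\CZ=\CZ_{H_1,\dots,H_s}$ such
that $\nn f_{H_1,\dots,H_s}=0$ if and only if $\E(f|\CZ)=0$. The operator
$\E(\cdot|\CZ)$ preserves $L^2(\mathcal Y)$ for every invariant
$\sigma$-algebra $\mathcal Y$.
\item We have
$\CZ_{H_1,\dots,H_s}\cap\CZ_{H'_1,\dots,H'_{s'}}\subset
\CZ_{(H_i+H'_j)_{i\leq s,\,j\leq s'}}$.
\end{enumerate}
\end{theorem}

The next argument follows the proof of the Bessel inequality in \cite{TZ16}.

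\begin{lemma}\label{L:concat}
Let $V\rtimes L$ act on $(X,\mu)$, let $\phi$ be bounded and $L$-invariant, and
let $m:=\dim V$. If $\nn\phi_{Kw_1,\dots,Kw_k}>0$ for some non-zero $w_i\in V$,
then $\nn\phi_{k^m}>0$.
\end{lemma}

\begin{proof}
By (B), we can choose $l_1,l_2,\ldots\in L$ so that each $l_jw_i$ avoids every
proper subspace spanned by some of the vectors $l_{j'}w_{i'}$ with $j'<j$. Then
any $m$ of the vectors $l_jw_i$ with distinct indices $j$ span $V$.

Let $P_j$ be the conditional expectation on $\CZ_{Kl_jw_1,\dots,Kl_jw_k}$. By
part (2) of Theorem~\ref{T:TZ}, these projections commute. Since $\phi$ is
$L$-invariant, $\norm{P_j\phi}_{L^2}^2$ is a positive number independent of
$j$. So for large $J$ we have
$$
\Bigl\langle\sum_{j\leq J}P_j\phi,\phi\Bigr\rangle>(m-1)\norm\phi_{L^2}^2.
$$
Diagonalizing the $P_j$ simultaneously, we find distinct $j_1,\dots,j_m$ with
$P_{j_1}\cdots P_{j_m}\phi\neq0$. This product is the conditional expectation
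on the intersection of the $m$ corresponding $\sigma$-algebras. By $m-1$
applications of part (3), the intersection is contained in $\CZ_{V,\dots,V}$,
with $k^m$ copies of $V$. The claim follows from part (2).
\end{proof}

\subsection{Proof of Theorem~\ref{T:II}}
We split each $f_i$ into $\E(f_i|\CI_G)$ and a remainder. By symmetry and
rescaling, it suffices to show that $\Lambda:=\int\prod f_i\,d\mu$ vanishes
when all $f_i$ are $1$-bounded and $\E(f_0|\CI_G)=0$. We define $f_i^\xi$ and
$\phi_i:=f_i^0$ as before. Put $\phi:=\phi_0$ and $\phi^\xi:=f_0^\xi$, and note
that $\phi$ is $L$-invariant.

We first show that
\begin{equation}\label{E:Vzero}
\E(\phi|\CI_V)=0.
\end{equation}
Call this function $\psi$. It is the $L^2$ limit of $\E_{v\in\Phi_N}\phi^v$,
where $\Phi_N$ is the product of $m$ copies of a F\o lner set in $K$. The inner
product $\langle\phi^\zeta,\phi^\xi\rangle$ takes a single value $b$ on the
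orbit $O$. By (D) and the Schwartz--Zippel lemma, for every $g\in G$ we have
$$
\langle g\cdot\psi,\psi\rangle=
\lim_{N\to\infty}\E_{v,v'\in\Phi_N}\langle\phi^{gv},\phi^{v'}\rangle=b.
$$
Hence $\psi$ is $G$-invariant, and so $\psi=\E(\phi|\CI_G)=0$.

Now suppose that $\Lambda\neq0$. By (A), there are distinct $v_i\in V$ such
that $\Lambda=\int\prod T^{\lambda v_i}\phi_i\,d\mu$ for all non-zero
$\lambda\in K$. We apply Lemma~\ref{L:control} to a limit joining, taking for
$\CA$ the scalar maps, and get
$$
\nn\phi_{K(v_0-v_1),\dots,K(v_0-v_k)}>0.
$$
Lemma~\ref{L:concat} gives $\nn\phi_s>0$ for $s:=k^m$. By part (1) of
Theorem~\ref{T:TZ}, we have $\nn\phi_{U,\dots,U}>0$, with $s$ copies of the
line $U$ from (C).

The $2^s$-th power of this seminorm is an iterated limit of averages of
$\int\Delta_h\phi\,d\mu$ over $h\in U^s$. In this limit we can discard those
$h$ for which the $2^s$ points $\sum_i\omega_ih_i$ are not distinct. For all
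other $h$, Theorem~\ref{T:I}, applied to the action of $S:=\GL_2(K)$ given by
(C), shows that
$$
\int\Delta_h\phi\,d\mu=\int|\E(\phi|\CI_S)|^{2^s}\,d\mu.
$$
So $\E(\phi|\CI_S)\neq0$, and as $\CI_S\subset\CI_U$ we get $\nn\phi_U>0$. A
second application of Lemma~\ref{L:concat}, now with $k=1$, gives
$\nn\phi_V>0$. This contradicts \eqref{E:Vzero}.\qed

\section{Proofs of the remaining results}

\subsection{Proof of Theorem~\ref{T:Main}}
We have to show that any two tuples of distinct points of $M$, of the same
length, give the same joint law. Both tuples are defined over a countably
infinite subfield. In case (b) we choose this subfield so that the form is
defined over it; the form is then isotropic over it as well. So we can assume
that $K$ is countable.

Let $G$ act on the path space of the process. For bounded measurable $u_i$, the
function $f_i:=u_i(Y_{\xi_i})$ is invariant under the stabilizer of $\xi_i$.
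Since $G$ is transitive, $\E(f_i|\CI_G)$ does not depend on the point $\xi_i$.
By Theorem~\ref{T:II}, the expectation of $\prod_iu_i(Y_{\xi_i})$ is therefore
the same for all tuples of distinct points.\qed

\subsection{Proof of Corollary~\ref{C:finite}}
Let $G=\GL_{d+1}(\F_q)$ act on $X:=G$ by left translations, and put
$f_i(x):=u_i(x^{-1}\xi_i)$. This function is invariant under the stabilizer of
$\xi_i$, and $\E(f_i|\CI_G)$ is the mean of $u_i$. Now apply
Theorem~\ref{T:I}.\qed

\subsection{Proof of Corollary~\ref{C:orders}}
As in \cite{JT22}, we recover the order from asymptotic ranks. For finite
$S\subset\P^1(K)$, put
$$
\rho^S_\xi:=|\{\zeta\in S\colon\zeta<\xi\}|/|S|.
$$
By $3$-transitivity, Lemma~\ref{L:gram} applies, for each $\xi$, to the
indicators of the events $\{\zeta<\xi\}$ with $\zeta\neq\xi$. So there are
random variables $\rho_\xi$ with
$\norm{\rho_\xi^S-\rho_\xi}_{L^2}\ll|S|^{-1/2}$, uniformly in $\xi$ and $S$.
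They form an invariant process, and almost surely $\xi<\xi'$ implies
$\rho_\xi\leq\rho_{\xi'}$.

By Theorem~\ref{T:Main}, this process is a mixture of i.i.d.\ processes. The
numbers $\rho^S_\xi$, $\xi\in S$, are exactly $j/|S|$ for $0\leq j<|S|$. Hence
the empirical distribution of $(\rho_\xi)_{\xi\in S}$ converges in probability
to Lebesgue measure on $[0,1]$ as $|S|\to\infty$. By the law of large numbers,
the $\rho_\xi$ are independent and uniform. In particular they are almost
surely distinct, and so they determine the order.\qed

\end{document}
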